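\documentclass[10pt,letterpaper,reqno]{amsart}
\usepackage{amssymb,amsmath,hyperref}

\let\Re=\undefined\DeclareMathOperator{\Re}{Re}
\let\Im=\undefined\DeclareMathOperator{\Im}{Im}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\qtq}[1]{\quad\text{#1}\quad}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}

\title[Inelastic collisions]{Inelasticity of soliton--potential collisions \\ for the focusing NLS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a soliton of the $3d$ focusing cubic NLS never collides elastically with a nontrivial, nonnegative, rapidly decaying potential: no solution converges to a moving soliton in both time directions. The potential may have any size, the soliton may have any frequency, impact parameter, and nonzero velocity, and no rate of convergence is assumed. The result follows from a more general theorem that forces the presence of radiation. We also show that every moving soliton is the forward limit of a solution that blows up in the past, and of one that scatters in the past. This decides which of three scenarios proposed by Baker, Li, and Murphy can occur.
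\end{abstract}

\maketitle

\section{Introduction}\label{S:intro}

This paper concerns collisions between a solitary wave and a fixed potential for the three-dimensional focusing cubic nonlinear Schr\"odinger equation
\begin{equation}\label{NLS}
i\partial_t u=-\Delta u+Vu-|u|^2u.
\end{equation}
Solutions are always continuous in time with values in $H^1(\R^3)$. Our standing assumption is that $V\in C^1(\R^3;\R)$ satisfies
\begin{equation}\label{V}
V\geq0,\quad V\not\equiv0,\qtq{and}|V(x)|+|\nabla V(x)|\lesssim_c e^{-c|x|}\ \text{ for every }c>0.
\end{equation}

Let $Q\in H^1$ be the positive radial solution of $-\Delta Q+Q=Q^3$. By a \emph{traveling wave} we mean a function
\begin{equation}\label{W}
W(t,x)=\alpha e^{i[\alpha^2t+x\cdot\xi-|\xi|^2t+\gamma_0]}Q(\alpha[x-2t\xi-x_0]),
\end{equation}
with $\alpha>0$, $\gamma_0\in\R$, and $\xi,x_0\in\R^3$. Such functions solve the equation without potential. If $\xi\neq0$, then $W$ leaves the region where $V$ is felt, and one may look for solutions of \eqref{NLS} such that
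\begin{equation}\label{out}
\lim_{t\to+\infty}\|u(t)-W(t)\|_{H^1}=0.
\end{equation}
A solution obeying \eqref{out} that also converges to a traveling wave as $t\to-\infty$ would describe an \emph{elastic} collision, in which the soliton is deflected or delayed but loses nothing. We show that this never happens.

\begin{theorem}\label{T1}
Let $V$ satisfy \eqref{V}, and let $W$ be any traveling wave with $\xi\neq0$.

(i) No global solution of \eqref{NLS} satisfies both \eqref{out} and
\[
\lim_{t\to-\infty}\|u(t)-W_-(t)\|_{H^1}=0
\]
for some traveling wave $W_-$.

(ii) Among the solutions of \eqref{NLS} satisfying \eqref{out}, there is one that blows up in finite time in the past, and there is one that is global and scatters in $H^1$ as $t\to-\infty$.
\end{theorem}

Part (i) comes from a statement about radiation that assumes no particular form for the solution in the past. If $u$ is global and bounded in $H^1$, then its \emph{incoming radiation}
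\[
u_-:=\operatorname*{w-lim}_{t\to-\infty}e^{-it\Delta}u(t)\in H^1
\]
is well defined (see Section~\ref{S:notation}). The next theorem is the main result of the paper.

\begin{theorem}\label{T2}
For all $K,\alpha>0$ there exists $\eps_0>0$ with the following property. Let $V$ satisfy \eqref{V}, and let $W$ be as in \eqref{W} with $\xi\ne0$. Let $u$ be a global solution of \eqref{NLS} satisfying \eqref{out} and $\sup_t\|u(t)\|_{H^1}\leq K$. Let $\omega$ be a unit vector with $\omega\cdot\xi>0$, and let $c<|\xi|$. If
\begin{equation}\label{nosol}
\limsup_{t\to-\infty}\|u(t)\|_{L^4(x\cdot\omega<2ct)}\leq\eps_0,
\end{equation}
then $\widehat{u_-}$ does not vanish identically on $\{k\in\R^3:k\cdot\omega>c\}$.
\end{theorem}

Informally, if no soliton arrives through the half-space in \eqref{nosol}, then radiation must. Applying the symmetry $u(t)\mapsto\bar u(-t)$ gives the corresponding statements for a pure incoming soliton.

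\smallskip

\emph{Context and motivation.}

\smallskip

For repulsive potentials, scattering below and at the ground state threshold was established in \cite{Hong,MMZ}. To exhibit nonscattering solutions above the threshold, Baker, Li, and Murphy \cite{BLM} constructed solutions obeying \eqref{out}. They assumed \eqref{V}, the inequality $x\cdot\nabla V\leq0$, and some restrictions on $(\alpha,\xi)$. They asked how such solutions behave in the past, and proposed three scenarios: blowup, scattering, and convergence to another traveling wave. By Theorem~\ref{T1}, the first two occur for every $W$ with $\xi\neq0$, and the third occurs for none.

It is widely expected that collisions in nonintegrable dispersive equations are inelastic. Proving this is difficult because the radiation can be extremely small, for instance when the soliton passes far from the potential. In addition, outside perturbative regimes there is no description of the solution during the collision. Our proof needs no such description, and so it also excludes other radiationless histories.

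\begin{corollary}\label{C}
Let $V$ satisfy \eqref{V}, and let $u$ be a global solution of \eqref{NLS} satisfying \eqref{out} with $\xi\neq0$. Suppose that $\xi_1,\dots,\xi_J\in\R^3$ either lie in a plane through the origin, or all satisfy $|\xi_j|\leq|\xi|$. Then it is impossible that
\[
u(t)=\sum_{j=1}^J\phi_j(t,\cdot-x_j(t))+o_{H^1}(1)\qtq{as}t\to-\infty,
\]
with each $\{\phi_j(t)\}_{t\le 0}$ precompact in $H^1$ and $x_j(t)/(2t)\to\xi_j$.
\end{corollary}

\begin{proof}
Such a solution is bounded in $H^1$, and $u_-=0$ by the dispersive estimate and precompactness. We claim that there is a unit vector $\omega$ with $\omega\cdot\xi>0$ and $\max_j\omega\cdot\xi_j<|\xi|$. In the first case, take a unit normal $\omega_0$ to the plane with $\omega_0\cdot\xi\geq0$, and tilt it slightly toward $\xi$. In the second case, take any $\omega$ with $\omega\cdot\xi>0$ that is parallel to none of the nonzero $\xi_j$. If $\max_j\omega\cdot\xi_j<c<|\xi|$, then the left side of \eqref{nosol} is zero. This contradicts Theorem~\ref{T2}.
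\end{proof}

The case $J=1$ gives Theorem~\ref{T1}(i). The corollary also shows that a pure outgoing soliton cannot come from a state trapped at the potential, from an excited solitary wave, or from the fusion of two solitons.

\smallskip

\emph{Outline of the proof.}

\smallskip

Take $\alpha=1$, $x_0=0$, and $\xi=ve_1$ with $v>0$, and write $x=(x_1,x')$. Long after the collision, the tail of the soliton still touches the potential, where it behaves like $t^{-1}e^{-iE_*t}$ with $E_*=(v-i)^2$. The Fourier--Laplace transform in time of $VW$ therefore has a logarithmic branch point at $E_*$. Up to a nonzero factor, the coefficient of the logarithm is $V\varphi_E$, where
\begin{equation}\label{phiE}
\varphi_E(x):=e^{i(v+\mu)x_1}I_0\bigl(\sqrt{1+\mu^2}\,|x'|\bigr),\qquad\mu=\mu(E):=\frac{E+1-v^2}{2v},
\end{equation}
and $I_0$ is the modified Bessel function. The function $\varphi_E$ is entire in $E$ and solves $-\Delta\varphi_E=E\varphi_E$.

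Absence of radiation means that the space-time Fourier transform of the forcing term in the equation vanishes on part of the paraboloid $E=k^2$. We continue this identity to complex $k$, up to the branch point. All other contributions turn out to be meromorphic there, so the coefficient of the logarithm must vanish. This says that $V$ does not scatter the incident wave $\varphi_E$ for $E$ near $E_*$. By analyticity the same is true for $E<0$, and this is impossible when $V\geq0$ and $V\not\equiv0$.

The continuation requires two estimates. The first is an expansion of $u$ as $t\to+\infty$ with error $\cO(e^{-bt})$ for every $b<2v$. The second is exponential decay of $u$ in the direction $-\omega$ at \emph{all} times. For the latter, we represent fast frequencies by the Duhamel formula from the past and the remaining frequencies by the Duhamel formula from the future. We then use the superlinearity of the cubic term to improve smallness to exponential decay.

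\smallskip

\emph{Related work and followup questions.}

\smallskip

To our knowledge, earlier proofs that an NLS soliton interacts inelastically with an inhomogeneity all rely on a small parameter. Examples are the splitting of fast solitons by a delta potential, due to Holmer, Marzuola, and Zworski \cite{HMZ}, and the work of Mu\~noz \cite{Munoz} on slowly varying media. See \cite{SH} for a recent account of the one-dimensional problem at intermediate speeds, and \cite{CM} for weak interactions of stable solitons with a potential in three dimensions.

For collisions of two solitons, inelasticity was proved by Martel and Merle for the quartic gKdV equation \cite{MM1} and for the $5d$ energy-critical wave equation \cite{MM2}. We share with \cite{MM2} the idea of detecting radiation at one end of time from refined asymptotics at the other. There the tails are polynomial and the detection is by channels of energy, while here the tails are exponential.

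Several of our tools are borrowed. The expansion in Section~\ref{S:asymptotics} follows Duyckaerts and Roudenko \cite{DR}, with a localized momentum as in \cite{MMT}. Splitting frequencies in the presence of an exponential weight comes from the work on unique continuation in \cite{KPV,IK}, and analytic continuation of the Fourier transform was used for unique continuation in \cite{Bourgain}. The final positivity argument is the analogue of the absence of imaginary transmission eigenvalues for a contrast of one sign; see \cite{CCH}.

We do not treat sign-changing potentials or the inverse-square potential. Corollary~\ref{C} also leaves open some histories with three or more solitons, at least one of which is faster than $W$. We expect that $u_-\neq0$ in that case too.

\smallskip

\emph{Outline of the paper.}

\begin{itemize}
\item Section~\ref{S:notation} collects notation and linear estimates.
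\item Section~\ref{S:rate} shows that the convergence in \eqref{out} is automatically exponential.
\item Section~\ref{S:asymptotics} derives the expansion of $u$ as $t\to+\infty$.
\item Section~\ref{S:examples} proves Theorem~\ref{T1}(ii). It is not used later.
\item Section~\ref{S:local} proves exponential localization in the absence of radiation.
\item Section~\ref{S:proof} analyzes the branch point and proves Theorem~\ref{T2}.
\end{itemize}

\section{Notation and preliminaries}\label{S:notation}

Condition \eqref{V} is preserved by scaling, rotation, and translation. We therefore assume from now on that $\alpha=1$, $x_0=0$, $\gamma_0=0$, and $\xi=ve_1$ with $v>0$. Then
\[
W(t)=\cT_tQ,\qtq{where}[\cT_tf](x):=e^{i[x\cdot\xi+(1-v^2)t]}f(x-2t\xi).
\]
We write $H=-\Delta+V$, $V_t=V(\cdot+2t\xi)$, $\langle f,g\rangle=\Re\int f\bar g$, and $\hat f(k)=\int e^{-ik\cdot x}f\,dx$. For $k\in\C^3$ we set $k^2=k_1^2+k_2^2+k_3^2$. We also define
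\[
M(f)=\int|f|^2,\qquad P(f)=2\Im\int\bar f\nabla f,\qquad E_0(f)=\int\tfrac12|\nabla f|^2-\tfrac14|f|^4.
\]
Implicit constants may depend on $V$, $v$, and the solution. The letter $\delta$ denotes a small positive constant that may change from line to line. Time derivatives of the mass, momentum, and energy, and of their localized versions, are justified at $H^1$ regularity by the usual regularization \cite{Cazenave}.

Since $V\geq0$, the operator $H$ has no eigenvalues and no resonance at zero. Hence \cite{GS} gives $\|e^{-itH}\|_{L^1\to L^\infty}\lesssim|t|^{-3/2}$, and \cite{KT} gives all Strichartz estimates for $e^{-itH}$, including the endpoint. Differentiating the equation and treating the term containing $\nabla V$ as a source gives the same estimates with one derivative.

If $u$ is global and bounded in $H^1$, then $Vu-|u|^2u$ is bounded in $L^1\cap L^2$. Thus $\frac{d}{dt}\langle u,e^{it\Delta}\phi\rangle=\cO(|t|^{-3/2})$ for Schwartz $\phi$, which proves that $u_-$ exists.

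Recall that $Q$ and its derivatives are $\cO(e^{-|x|})$. If $u=\cT_t[Q+z]$, then \eqref{NLS} becomes
\begin{equation}\label{zeq}
\partial_tz+\cL z+iV_tz=iR(z)-iV_tQ,
\end{equation}
where
\[
\cL=iL,\qquad Lz=-\Delta z+z-2Q^2z-Q^2\bar z,\qquad R(z)=2Q|z|^2+Qz^2+|z|^2z.
\]
The operator $L$ is real-linear and symmetric for $\langle\cdot,\cdot\rangle$. The following facts can be found in \cite{DR}; see also \cite[Lemma~2.1]{BLM}.

\begin{lemma}\label{L:spec}
The kernel of $\cL$ is the real span of $iQ,\partial_1Q,\partial_2Q,\partial_3Q$. The real spectrum of $\cL$ is $\{0,\pm\lambda\}$ for some $\lambda>0$, and $\cL Y^\pm=\pm\lambda Y^\pm$ for nonzero Schwartz functions $Y^\pm$. Let $\Pi$ be the orthogonal projection onto $\ker\cL$, and set $A^\pm(f)=\langle if,Y^\pm\rangle$. Then $A^-(Y^+)\neq0$, and
\begin{equation}\label{coer}
C^{-1}\|f-\Pi f\|_{H^1}^2\leq\langle Lf,f\rangle+C|A^+(f)|^2+C|A^-(f)|^2.
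\end{equation}
\end{lemma}

Note that $A^\pm(\cL f)=\mp\lambda A^\pm(f)$. Fix $\sigma\in(0,1)$ with $1+\sigma<\Re\sqrt{1+i\lambda}$.

\begin{lemma}\label{L:decay}
If $j\geq1$, $Z\in H^2$, and $|(\cL-j\lambda)Z|\lesssim e^{-2|x|}$, then $|Z|+|\nabla Z|\lesssim e^{-(1+\sigma)|x|}$.
\end{lemma}

\begin{proof}
As $Z$ is bounded, $(1+ij\lambda-\Delta)Z=\cO(e^{-2|x|})$. Convolve with the Green's function $e^{-\sqrt{1+ij\lambda}|x|}/(4\pi|x|)$ and with its gradient.
\end{proof}

For a unit vector $\omega$, put $D_\omega=-i\omega\cdot\nabla$.

\begin{lemma}\label{L:mult}
(i) If $\chi:\R\to\C$ has bounded variation and $2\leq r\leq\infty$, then
\[
\|\chi(D_\omega)e^{i\tau\Delta}\|_{L^{r'}\to L^r}\lesssim(\|\chi\|_{L^\infty}+\operatorname{Var}\chi)\,|\tau|^{-3(\frac12-\frac1r)}.
\]

(ii) Let $\chi$ be smooth, with $\chi$ and all its derivatives bounded. Suppose that $\tau(p-c)\geq0$ for all $p\in\operatorname{supp}\chi$. Then for $b\in\R$, $d>0$, and $n\geq1$,
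\[
\bigl\|\one_{\{x\cdot\omega<b+2c\tau-d\}}\,\chi(D_\omega)e^{i\tau\Delta}\,\one_{\{x\cdot\omega\geq b\}}\bigr\|_{L^2\to L^2}\leq\|\chi^{(n)}\|_{L^\infty}\,d^{-n}.
\]
\end{lemma}

\begin{proof}
(i) The kernel is the product of the two-dimensional Schr\"odinger kernel and a one-dimensional oscillatory integral, which is controlled by van der Corput's lemma. This gives the case $r=\infty$, and we interpolate with $r=2$.

(ii) The transverse flow is unitary, so we may work in one dimension. By translation and Galilean invariance, take $b=c=0$. Let $f\in C_c^\infty(0,\infty)$ and $g\in C_c^\infty(-\infty,-d)$ have unit $L^2$ norm. We must bound $\int\chi\Phi\,dp$, where $\Phi(p)=\frac1{2\pi}e^{-i\tau p^2}\hat f(p)\hat g(-p)$ is entire. By Plancherel's theorem,
\[
\int_{\tau p\geq0}|\Phi(p-iq)|\,dp\leq e^{-qd}\qtq{for}q\geq0.
\]
On $\{\tau p\geq0\}$, the function $\Phi_n(p)=\int_0^\infty\Phi(p-iq)\frac{q^{n-1}}{(n-1)!}\,dq$ therefore has $L^1$ norm at most $d^{-n}$. It decays rapidly along with its derivatives, and $\Phi_n^{(n)}=(-i)^n\Phi$. Now integrate by parts $n$ times.
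\end{proof}

\section{Exponential convergence}\label{S:rate}

In this section we show that \eqref{out} always comes with a rate.

\begin{proposition}\label{P:rate}
If a solution $u$ satisfies \eqref{out}, then $\|u(t)-W(t)\|_{H^1}\lesssim e^{-\delta t}$ for large $t$.
\end{proposition}

We begin with the standard modulation argument, as in \cite[Sections~3--4]{BLM}. For large $t$ we can write
\[
u(t)=\cT_t\bigl[e^{i\gamma(t)}(Q+z(t))(\cdot-y(t))\bigr],\qquad\Pi z(t)=0,
\]
with $(\gamma,y)\in C^1$ and $|\gamma|+|y|+\|z\|_{H^1}\to0$. In this section only, $z$ denotes this modulated remainder. It solves
\[
i\partial_tz=Lz+V_t(\cdot+y)(Q+z)+\dot\gamma(Q+z)+i\dot y\cdot\nabla(Q+z)-R(z).
\]
Differentiating $\Pi z=0$, and using that $A^\pm$ vanish on $\ker\cL$, we obtain
\begin{equation}\label{mod}
|\dot\gamma|+|\dot y|\lesssim\|z\|_{H^1}+e^{-vt},\qquad\bigl|\tfrac{d}{dt}A^\pm(z)\mp\lambda A^\pm(z)\bigr|\lesssim\|z\|_{H^1}^2+e^{-vt}.
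\end{equation}

Set $\tilde W=\cT_t[e^{i\gamma}Q(\cdot-y)]$ and $w=u-\tilde W$. For large $T$, define
\[
m=m(T):=\sup_{t\geq T}\|z(t)\|_{H^1}+e^{-vT}.
\]
Then $(i\partial_t-H)w=F:=G-|w|^2w$, where each term of $G$ contains a factor of the translated profile $Q$ or $\nabla Q$. By \eqref{mod} and Sobolev embedding, for $t\geq T$ we have
\begin{equation}\label{Fbd}
\|w\|_{H^1}+\|e^{\frac12|x-2t\xi|}G\|_{L^2}+\|F\|_{W^{1,1}\cap W^{1,6/5}\cap L^2}\lesssim m.
\end{equation}
We will show that only a small fraction of $w$ ever meets the potential.

\begin{lemma}\label{L:far}
For large $T$, all $t\geq T$, and all $D\geq1$,
\[
\|F(t)\|_{L^1(|x-2t\xi|>D)}\lesssim mD^{-\frac12}\qtq{and}\|F(t)\|_{L^{6/5}(|x-2t\xi|>D)}\lesssim mD^{-\frac23}.
\]
\end{lemma}

\begin{proof}
Let $a(D)=\sup_{t\geq T}\|w(t)\|_{L^4(|x-2t\xi|>D)}\lesssim m$. By \eqref{Fbd} and interpolation with $L^2$, it is enough to show $a(D)\lesssim mD^{-1/4}$ for large $D$.

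Fix $t\geq T$. Partition $[t,\infty)$ into $I_0=[t,t+1]$ and $I_S=[t+S,t+2S]$, where $S=1,2,4,\dots$. Let $w_S$ solve $(i\partial_t-H)w_S=\one_{I_S}F$ and vanish to the right of $I_S$. At each time, $w_S$ is a difference of linear evolutions of values of $w$, so $\|w_S\|_{H^1}\lesssim m$. Since $w\to0$, we have $w(t)=\sum_Sw_S(t)$. For $S\geq1$ the dispersive estimate gives $\|w_S(t)\|_{L^\infty}\lesssim mS^{-1/2}$. Thus the terms with $S>D/(16v)$ contribute $\cO(mD^{-1/4})$ in $L^4$.

For the remaining terms, let $\chi(x)$ be a cutoff at scale $D$, equal to $1$ for $|x-2t\xi|\geq D$ and to $0$ for $|x-2t\xi|\leq\frac34D$. If $s\in I_S$, then $|x-2s\xi|\geq\frac12D$ on its support. Write
\[
\chi w_S(t)=f_S+g_S,\qquad f_S:=i\int_{I_S}e^{-i(t-s)H}\chi F(s)\,ds.
\]
Here $g_S$ is the Duhamel integral of $[\Delta,\chi]w_S$. Hence $\|g_S\|_{L^2}\lesssim m(1+S)/D$, and so $\|f_S\|_{L^2}\lesssim m$.

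For $S\geq1$ we have
\[
\|f_S\|_{L^\infty}\lesssim mS^{-\frac12}\bigl(a(\tfrac D2)^2+e^{-D/8}\bigr),\qquad\|g_S\|_{L^\infty}\lesssim mS^{-\frac12}.
\]
Interpolating with the $L^2$ bounds gives
\[
\|\chi w_S(t)\|_{L^4}\lesssim mS^{-\frac14}\bigl(a(\tfrac D2)+e^{-D/16}\bigr)+mS^{\frac14}D^{-\frac12}.
\]
For $S=0$, the $L^{4/3}\to L^4$ dispersive estimate gives $\|f_0\|_{L^4}\lesssim a(\frac D2)^3+me^{-D/8}$. The Strichartz estimates give $\|f_0\|_{H^1}\lesssim m$. Therefore $\|g_0\|_{H^1}\lesssim m$ and $\|g_0\|_{L^4}\lesssim mD^{-1/4}$.

Summing in $S$, we find $a(D)\leq Cm\,a(\frac D2)+CmD^{-1/4}$. Since $Cm\leq\frac12$ for large $T$, iteration completes the proof.
\end{proof}

\begin{lemma}\label{L:cross}
For large $T$, we have $\|e^{-|x|}w\|_{L^2([T,\infty)\times\R^3)}\lesssim T^{-\delta}m$.
\end{lemma}

\begin{proof}
We estimate $i\int_t^\infty e^{-i(t-s)H}F\,ds$ with $F$ truncated to a bounded time interval. All bounds are uniform in the truncation, so the lemma follows from $w\to0$ and Fatou's lemma.

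Let $F_1(s)$ be $F(s)$ multiplied by a smooth cutoff that is supported in $|x-2s\xi|\leq vs$ and equals $1$ for $|x-2s\xi|\leq\frac12vs$. Put $w_1(t)=i\int_t^\infty e^{i(t-s)\Delta}F_1(s)\,ds$. Then $(i\partial_t-H)(w-w_1)=F-F_1+Vw_1$. The endpoint Strichartz estimate and Lemma~\ref{L:far} give, on $[T,\infty)$,
\[
\|w-w_1\|_{L^2_tL^6_x}\lesssim mT^{-\frac16}+\|e^{-|x|}w_1\|_{L^2_{t,x}}.
\]
Moreover, $w_1(t)$ is $\cO(m)$ in $L^2+L^\infty$. It therefore suffices to prove that, for some small $\eps>0$,
\begin{equation}\label{cross1}
\|w_1(\cdot,x)\|_{L^2([\tau,2\tau])}\lesssim m\tau^{-\delta}\qtq{whenever}\tau\geq T,\ |x|\leq\tau^\eps.
\end{equation}

Let $t\in[\tau,2\tau]$. The support of $F_1(s)$ is at distance $\gtrsim\tau$ from $x$. One integration by parts in the free kernel thus gives
\[
|e^{i(t-s)\Delta}F_1(s)(x)|\lesssim m\tau^{-1}(s-t)^{-\frac12}.
\]
Hence the times $s-t\lesssim\tau^{1-\eps}$ contribute $\cO(m\tau^{-(1+\eps)/2})$ to $w_1(t,x)$. By the dispersive estimate, so do the times $s-t\gtrsim\tau^{1+\eps}$. For the intermediate times, Lemma~\ref{L:far} gives the same bound for the part of $F_1(s)$ at distance at least $\tau^{2\eps}$ from $2s\xi$. All three contributions are consistent with \eqref{cross1}.

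It remains to treat the source points $2s\xi+y'$ with $|y'|\leq\tau^{2\eps}$, for $\tau^{1-\eps}\lesssim s-t\lesssim\tau^{1+\eps}$. We may take this region of $(t,s)$ to be a union of grid squares of side $\sim\tau^{3/5}$. Fix $y'$ and set $b=y'-x$. Up to a constant and unimodular factors depending only on $t$ or only on $s$, the kernel is
\[
(s-t)^{-\frac32}e^{-i\phi(t,s)},\qquad\phi(t,s)=\frac{|2t\xi+b|^2}{4(s-t)}.
\]
We have
\[
-\partial_t\partial_s\phi=\frac{\xi\cdot(2t\xi+b)}{(s-t)^2}+\frac{|2t\xi+b|^2}{2(s-t)^3}\gtrsim\tau^{-1-2\eps},\qquad|\partial^3\phi|\lesssim\tau^{-2+4\eps}.
\]
On each square, freeze the amplitude and replace $\phi$ by its quadratic Taylor polynomial. The relative error in the kernel is $\cO(\tau^{-1/5+C\eps})$. We use Plancherel's theorem for the main term and Schur's test for the error. The $L^2_s\to L^2_t$ norm on one square is then
\[
\lesssim\tau^{-\frac32+C\eps}\bigl(\tau^{\frac12}+\tau^{\frac35-\frac15}\bigr)\lesssim\tau^{-1+C\eps}.
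\]
Each row and each column contains $\cO(\tau^{2/5+\eps})$ squares, so the full operator has norm $\cO(\tau^{-3/5+C\eps})$. Finally, by \eqref{Fbd} and Cauchy--Schwarz,
\[
\int_{|y'|\leq\tau^{2\eps}}\|F_1(s,2s\xi+y')\|_{L^2_s(\tau\leq s\lesssim\tau^{1+\eps})}\,dy'\lesssim m\tau^{\frac12+C\eps}.
\]
This last contribution to \eqref{cross1} is therefore $\cO(m\tau^{-1/10+C\eps})$, which is acceptable for small $\eps$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:rate}]
Consider
\[
\mathcal F(t)=E_0(u)+\tfrac12\int V|u|^2+\tfrac12(1+v^2)M(u)-\tfrac12\xi\cdot P(u).
\]
Then $\mathcal F'=\int\xi\cdot\nabla V|u|^2$. Expanding around $Q$ gives
\[
\mathcal F(t)-\mathcal F(\infty)=\tfrac12\langle Lz,z\rangle+\tfrac12\int V|u|^2+\cO(\|z\|_{H^1}^3).
\]
By \eqref{coer} and Lemma~\ref{L:cross}, it follows that
\[
\|z(t)\|_{H^1}\lesssim|A^+(z(t))|+|A^-(z(t))|+T^{-\delta}m(T)+e^{-vT}\qtq{for}t\geq T.
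\]
In \eqref{mod}, we integrate the equation for $A^+$ from $+\infty$ and that for $A^-$ from $T$. This gives
\[
|A^+(z(t))|+|A^-(z(t))|\lesssim e^{-\lambda(t-T)}m(T)+m(T)^2+e^{-vT}.
\]
Hence $m(T+T_1)\leq\frac12m(T)+Ce^{-vT}$ for a fixed large $T_1$ and all large $T$. So $m$ decays exponentially, and by \eqref{mod} so do $\gamma$ and $y$.
\end{proof}

\section{Refined asymptotics}\label{S:asymptotics}

We next describe $u$ up to an error nearly as small as the overlap $e^{-2vt}$ of the soliton with the potential.

\begin{proposition}\label{P:asym}
Suppose a solution $u$ satisfies \eqref{out}. Then there is a function $U$ on $[0,\infty)\times\R^3$ such that
\begin{equation}\label{U}
|U-W|\lesssim e^{-(1+\sigma)|x-2t\xi|},\qquad\bigl|(i\partial_t+\Delta)U+|U|^2U\bigr|\lesssim e^{-2vt}e^{-2|x-2t\xi|},
\end{equation}
and $\|u(t)-U(t)\|_{H^1}\lesssim_b e^{-bt}$ for every $b<2v$ and all large $t$.
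\end{proposition}

The proof uses an estimate for the linear equation
\begin{equation}\label{lin}
\partial_tr+\cL r+iV_tr=f.
\end{equation}
Let $X(t)=C_tH^1\cap L^2_tW^{1,6}$ and $N(t)=L^1_tH^1$, both on the interval $[t,t+1]$. Set
\[
\|r\|_{X^a_T}=\sup_{t\geq T}e^{a(t-T)}\|r\|_{X(t)},\qquad\|f\|_{N^a_T}=\sup_{t\geq T}e^{a(t-T)}\|f\|_{N(t)}.
\]
By the Strichartz estimates, solutions of \eqref{lin} obey $\|r\|_{X(t)}\lesssim\|r(t)\|_{H^1}+\|f\|_{N(t)}$. Since $W^{1,6}\subset L^\infty$, on bounded subsets of $X(t)$ we also have
\begin{equation}\label{Rdiff}
\|R(z)-R(\tilde z)\|_{N(t)}\lesssim(\|z\|_{X(t)}+\|\tilde z\|_{X(t)})\|z-\tilde z\|_{X(t)}.
\end{equation}

\begin{lemma}\label{L:lin}
Let $a>0$, and let $T$ be large depending on $a$. If $r\in X^a_T$ solves \eqref{lin}, then
\[
\|r\|_{X^a_T}\lesssim_a\|f\|_{N^a_T}+\sup_{t\geq T}e^{a(t-T)}|A^-(r(t))|.
\]
\end{lemma}

\begin{proof}
Let $w=\cT_tr$. Let $\chi=\chi_0(x_1/(vt))$, where $\chi_0$ is smooth and nondecreasing, $\chi_0=0$ on $(-\infty,\frac12]$, and $\chi_0=1$ on $[1,\infty)$. Define
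\[
B(t)=\int|\nabla w|^2+(1+v^2+V)|w|^2-2v\chi\Im(\bar w\partial_1w)-2|W|^2|w|^2-\Re(\bar W^2w^2)\,dx.
\]
If $V$ is replaced by $0$ and $\chi$ by $1$, this is $\langle Lr,r\rangle$, which is conserved by $e^{-t\cL}$.

We first claim that
\begin{equation}\label{B1}
|B'(t)|\lesssim t^{-1}\|r\|_{H^1}^2+\|r\|_{H^1}\|f\|_{H^1}.
\end{equation}
The terms containing $f$ are clearly acceptable. The terms containing neither $f$ nor $W$ are those arising for the flow $e^{-itH}$. By conservation of mass and energy and the local momentum identity, their coefficients are derivatives of $\chi$ or $\chi\partial_1V$, all of which are $\cO(t^{-1})$. Among the terms containing $W$, those without a factor of $V$, $1-\chi$, or one of their derivatives cancel, by the conservation law just mentioned. The others have exponentially small coefficients. This proves \eqref{B1}.

Next, observe that
\[
|\nabla w|^2+v^2|w|^2-2v\chi\Im(\bar w\partial_1w)\geq|\nabla w-iv\chi e_1w|^2.
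\]
Choose $\Theta(t,x_1)$ with $\partial_1\Theta=v(1-\chi)$ and $\Theta=0$ for $x_1\geq vt$, and let $\tilde r=\cT_t^{-1}[e^{i\Theta}w]$. Then $B\geq\langle L\tilde r,\tilde r\rangle-Ct^{-1}\|r\|_{H^1}^2$. The factor $e^{i\Theta}$ has bounded gradient and equals $1$ within distance $vt$ of the soliton. Applying \eqref{coer} to $\tilde r$ therefore yields
\begin{equation}\label{B2}
\|r-\Pi r\|_{H^1}^2\lesssim|B|+|A^+(r)|^2+|A^-(r)|^2+t^{-1}\|r\|_{H^1}^2.
\end{equation}

Finally, \eqref{lin} and $\cL\Pi=0$ give
\begin{align*}
\bigl|\tfrac d{dt}A^+(r)-\lambda A^+(r)\bigr|&\lesssim\|f\|_{L^2}+t^{-1}\|r\|_{L^2},\\
\bigl\|\tfrac d{dt}\Pi r\bigr\|_{H^1}&\lesssim\|r-\Pi r\|_{L^2}+\|f\|_{L^2}+t^{-1}\|r\|_{L^2}.
\end{align*}
We integrate these two inequalities and \eqref{B1} from $+\infty$, and use \eqref{B2}. If $\kappa$ denotes the right side in the statement of the lemma, the result is
\[
\|r\|_{X^a_T}\lesssim_aT^{-\frac12}\|r\|_{X^a_T}+(\kappa\|r\|_{X^a_T})^{\frac12}+\kappa.
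\]
For large $T$ this implies the lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:asym}]
Say that $r$ has \emph{rate $a$} if $\|r\|_{X(t)}\lesssim e^{-at}$, and similarly for sources $f$ using $N(t)$. We first record the following fact.

\smallskip

$(*)$ \emph{Suppose that $r$ solves \eqref{lin} and has a positive rate, and that $f$ has rate $b\in(0,2v]$. Then for some $A\in\R$, the function $r-Ae^{-\lambda t}Y^+$ has every rate $b'<b$.}

\smallskip

Indeed, Lemma~\ref{L:decay} applies to $Y^+$ and to $\overline{Y^-}$, so $\|V_tY^\pm\|_{H^1}\lesssim e^{-2vt}$. It follows that $|(\frac d{dt}+\lambda)A^-(r)|\lesssim\|f\|_{L^2}+e^{-2vt}$. We may therefore choose $A$ so that $A^-(r-Ae^{-\lambda t}Y^+)=\cO(e^{-b't})$ for every $b'<b$. Subtracting $Ae^{-\lambda t}Y^+$ changes the source by a term of rate $2v$. Lemma~\ref{L:lin}, applied for every large $T$ with one small fixed $a$, now gives $(*)$.

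Write $u=\cT_t[Q+z]$. By Proposition~\ref{P:rate}, equation \eqref{zeq}, and the Strichartz estimates, $z$ has a positive rate. If $z$ has rate $a$, then the right side of \eqref{zeq} has rate $\min\{2a,2v\}$. Finitely many applications of $(*)$ show that $z$ has every rate below $\min\{\lambda,2v\}$. If $\lambda\geq2v$, we take $U=W$.

If $\lambda<2v$, one more application gives $A\in\R$ such that $z-Ae^{-\lambda t}Y^+$ has a rate greater than $\lambda$. Fix $J$ with $(J+1)\lambda\geq2v$. Following \cite{DR}, let
\[
z_J=\sum_{j=1}^Je^{-j\lambda t}Z_j,\qquad Z_1=AY^+,
\]
where for $j\geq2$ we require $(\cL-j\lambda)Z_j$ to equal the coefficient of $e^{-j\lambda t}$ in $iR(z_{j-1})$. These equations are solvable by Lemma~\ref{L:spec}. Inductively, Lemma~\ref{L:decay} gives $|Z_j|+|\nabla Z_j|\lesssim e^{-(1+\sigma)|x|}$. By construction, $\partial_tz_J+\cL z_J-iR(z_J)$ and its gradient are $\cO(e^{-(J+1)\lambda t}e^{-3|x|})$. Thus $U=\cT_t[Q+z_J]$ satisfies \eqref{U}.

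The difference $r=z-z_J$ has some rate $a>\lambda$. By \eqref{Rdiff}, it solves \eqref{lin} with a source of rate $\min\{a+\lambda,2v\}$. The constant furnished by $(*)$ must now vanish, because $r=o(e^{-\lambda t})$. Hence $r$ has every rate below $\min\{a+\lambda,2v\}$. Repeating this finitely many times completes the proof.
\end{proof}

\section{Blowup and scattering}\label{S:examples}

Here we prove Theorem~\ref{T1}(ii). We arrange for the instability of the soliton to take effect, backward in time, while the soliton is still far from the potential.

We use the solutions $Q^\pm(t)=e^{it}(Q+z^\pm(t))$ of the equation with $V=0$ that were constructed in \cite{DR}. They exist for $t\geq0$, have the same mass and energy as $Q$, and satisfy $\|z^\pm(t)\|_{H^1}\lesssim e^{-\lambda t}$. The solution $Q^-$ is global and scatters as $t\to-\infty$. The solution $Q^+$ satisfies $\|\nabla Q^+(t)\|_{L^2}>\|\nabla Q\|_{L^2}$ throughout its lifespan.

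\begin{lemma}\label{L:exist}
Fix a sign, $0<a<\min\{\lambda,v\}$, and a sufficiently large $t_0$. For all large $T$ there is a solution $u_T=\cT_t\psi_T$ of \eqref{NLS} on $[T,\infty)$ such that
\[
\lim_{T\to\infty}\|\psi_T-Q-z^\pm(\cdot-T+t_0)\|_{X^a_T}=0.
\]
In particular, $u_T$ satisfies \eqref{out}.
\end{lemma}

\begin{proof}
We first construct a linear solution operator for \eqref{lin} that is bounded from $N^a_T$ to $X^a_T$, uniformly for large $T$. Let $\Pi_+g=A^-(g)Y^+/A^-(Y^+)$. If $f$ vanishes for large $t$, let $r_0$ be the solution of
\[
\partial_tr_0+\cL r_0=(1-\Pi_+)(f-iV_tr_0)
\]
that vanishes for large $t$. Then $A^-(r_0)\equiv0$, and $\|\Pi_+(iV_tr_0)\|_{H^1}\lesssim e^{-2vt}\|r_0\|_{L^2}$. So Lemma~\ref{L:lin} gives $\|r_0\|_{X^a_T}\lesssim\|f\|_{N^a_T}$. This construction extends to every $f\in N^a_T$, since the time truncations of $f$ converge in $N^{a/2}_T$.

Next solve $(\partial_t+\lambda)r_1=\Pi_+(f-iV_tr_0)$ with $r_1(T)=0$. Since $a<\lambda$, we have $\|r_1\|_{X^a_T}\lesssim\|f\|_{N^a_T}$. The sum $r_0+r_1$ solves \eqref{lin} with source $f+iV_tr_1$, and $\|V_tr_1\|_{N^a_T}\lesssim e^{-2vT}\|f\|_{N^a_T}$. A Neumann series now yields the desired operator.

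Let $\tilde z=z^\pm(\cdot-T+t_0)$ and $\psi_T=Q+\tilde z+r$. We must solve \eqref{lin} with
\[
f=i[R(\tilde z+r)-R(\tilde z)]-iV_t(Q+\tilde z).
\]
The last term tends to zero in $N^a_T$ as $T\to\infty$, because $a<v$ and $\{e^{as}z^\pm(s)\}_{s\geq0}$ is precompact in $H^1$. For large $t_0$, estimate \eqref{Rdiff} and the contraction mapping principle complete the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}(ii)]
\emph{Scattering.} Choose the minus sign. Let $\Phi$ solve the equation with $V=0$ and data $\Phi(0)=e^{ix\cdot\xi}Q^-(t_0)$. By Galilean invariance, $\Phi$ has finite $H^1$ Strichartz norms on $(-\infty,0]$. Up to a constant phase, $u_T(T)=\Phi(0,\cdot-2T\xi)+o_{H^1}(1)$. On $(-\infty,T]$, the function $\Phi(t-T,x-2T\xi)$ solves \eqref{NLS} up to an error of size
\[
\|V(\cdot+2T\xi)\Phi\|_{L^2((-\infty,0];W^{1,6/5})}.
\]
This tends to zero by dominated convergence. The standard stability argument based on the Strichartz estimates for $e^{-itH}$ (as in \cite{Hong,MMZ}) shows that, for large $T$, the solution $u_T$ is global and has finite $H^1$ Strichartz norms on $(-\infty,T]$. Then $Vu_T-|u_T|^2u_T\in L^2((-\infty,T];W^{1,6/5})$, so $u_T$ scatters as $t\to-\infty$.

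\emph{Blowup.} Choose the plus sign, and write $\psi=\psi_T=Q+z$. The localized mass identity for \eqref{zeq} gives
\[
\bigl|\tfrac d{dt}\|\min\{|x|,n\}z\|_{L^2}\bigr|\lesssim\|z\|_{H^1}+e^{-vt}
\]
uniformly in $n$. Integrating from $+\infty$, we see that $I(t):=\|x\psi(t)\|_{L^2}^2$ satisfies $I(T)\leq C_0$ uniformly in $T$. Since $6E_0(Q)=\|\nabla Q\|_{L^2}^2$, the virial identity reads
\begin{equation}\label{virial}
I''=24\bigl[E_0(\psi)-E_0(Q)\bigr]-4\bigl[\|\nabla\psi\|_{L^2}^2-\|\nabla Q\|_{L^2}^2\bigr]-4\int x\cdot\nabla V_t|\psi|^2.
\end{equation}

The same computations show that the variance of $Q^+$ is finite and strictly concave on $[0,\infty)$. As it is positive, its derivative is positive. We have $I'=4\Im\int\bar\psi\,x\cdot\nabla\psi$, and $\psi_T(T)\to e^{-it_0}Q^+(t_0)$ in $H^1$ with bounded variance. Thus, for some $\kappa>0$ and all large $T$,
\[
I'(T)\geq2\kappa\qtq{and}\|\nabla\psi(T)\|_{L^2}>\|\nabla Q\|_{L^2}.
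\]

Consider an interval $[t_1,T]$ in the lifespan, of length at most $C_0/\kappa+1$, on which $I'\geq\kappa$ and $\|\nabla\psi\|_{L^2}\geq\|\nabla Q\|_{L^2}$. There $I\leq C_0$, and hence
\[
\int\bigl(V_t+(1+|x|)|\nabla V_t|\bigr)|\psi|^2\lesssim T^{-1}.
\]
Since $\frac d{dt}[E_0(\psi)+\frac12\int V_t|\psi|^2]=\int\xi\cdot\nabla V_t|\psi|^2$, we get $E_0(\psi)=E_0(Q)+o(1)$ on this interval as $T\to\infty$. By \eqref{virial}, $I''\leq o(1)$, and so in fact $I'>\kappa$.

The inequality for the gradient is also strict. To see this, we argue as in \cite{Banica} and note that
\[
\min_{\beta\in\R}\|\nabla(e^{i\beta|x|^2}\psi)\|_{L^2}^2=\|\nabla\psi\|_{L^2}^2-\frac{(I')^2}{16I}\leq\|\nabla\psi\|_{L^2}^2-\frac{\kappa^2}{16C_0}.
\]
We have $M(\psi)=M(Q)$, and $Q$ optimizes the Gagliardo--Nirenberg inequality \cite{Weinstein}. If $\|\nabla\psi\|_{L^2}=\|\nabla Q\|_{L^2}$, it would follow that $\|\psi\|_{L^4}^4\leq\|Q\|_{L^4}^4-\delta$. This contradicts $E_0(\psi)=E_0(Q)+o(1)$.

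By continuity, both inequalities persist for as long as the solution exists in $[T-C_0/\kappa-1,T]$. Since $I$ cannot become negative, the solution blows up in that interval.
\end{proof}

\section{Exponential localization}\label{S:local}

We now start the proof of Theorem~\ref{T2}, arguing by contradiction. Increasing $c$ if necessary, we assume for the rest of the paper that $u$ is global, satisfies \eqref{out} and $\sup_t\|u(t)\|_{H^1}\leq K$, and that for some $c_0\in(0,v)$,
\begin{equation}\label{contra}
\limsup_{t\to-\infty}\|u(t)\|_{L^4(x\cdot\omega<2c_0t)}\leq\eps_0\qtq{and}\widehat{u_-}=0\ \text{ on }\{k\cdot\omega>c_0\}.
\end{equation}
Here $\omega\cdot\xi>0$, and $\eps_0=\eps_0(K)$ is chosen in the proof of Lemma~\ref{L:initial}. We fix $c_1\in(c_0,v)$.

Let $\theta(t)$ be smooth, with $\theta=0$ for $t\leq0$ and $\theta=1$ for $t\geq1$. With $U$ from Proposition~\ref{P:asym}, set $h=u-\theta U$. Then
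\begin{equation}\label{h}
\|h(t)\|_{H^1}\lesssim_b\min\{1,e^{-bt}\}\qtq{for}t\in\R,\ 0<b<2v,
\end{equation}
and
\begin{equation}\label{heq}
(i\partial_t+\Delta)h=G:=Vh+S,\qquad S=\theta VW-i\theta'W+S_1.
\end{equation}
Explicitly,
\[
S_1=(\theta V-i\theta')(U-W)-\theta\bigl[(i\partial_t+\Delta)U+|U|^2U\bigr]-\bigl[|u|^2u-\theta|U|^2U\bigr].
\]
By \eqref{U} and \eqref{V},
\begin{equation}\label{S1}
|S_1|\lesssim|h|^3+\one_{\{t\geq0\}}\Bigl[e^{-(1+\sigma)|x-2t\xi|}\bigl(|h|+e^{-2vt}\bigr)+e^{-2(1+\sigma)vt}e^{-2|x|}\Bigr].
\end{equation}

We will use complex frequencies and weights of the form
\begin{equation}\label{k}
k=\zeta\omega+\eta,\quad\zeta=p-iq,\qquad\rho_{q,c}(t,x)=e^{q(2ct-x\cdot\omega)},
\end{equation}
where $p\in\R$, $q>0$, and $\eta\in\R^3$ is orthogonal to $\omega$. They are related by $|e^{ik^2t-ik\cdot x}|=\rho_{q,p}(t,x)$. Note also that
\begin{equation}\label{rho}
\rho_{q,c}(t,x)\leq e^{2q(c-\omega\cdot\xi)t}e^{q|x-2t\xi|}.
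\end{equation}

\begin{proposition}\label{P:local}
For all $q\in(0,1)$,
\begin{equation}\label{Pq}
\sup_{t\in\R}\|\rho_{q,c}h(t)\|_{L^4}<\infty\qtq{for every}c\in(c_1,v).
\end{equation}
Moreover, for $k$ as in \eqref{k} with $c_1<p<v$ and $0<q<1$,
\begin{equation}\label{vanish}
\iint_{\R\times\R^3}e^{ik^2t-ik\cdot x}G(t,x)\,dx\,dt=0,
\end{equation}
and the integral converges absolutely.
\end{proposition}

The main step is to obtain some exponential decay from the smallness in \eqref{contra}.

\begin{lemma}\label{L:initial}
If $\eps_0(K)$ is sufficiently small, then \eqref{Pq} holds for all sufficiently small $q>0$.
\end{lemma}

\begin{proof}
Let $\Lambda$ be large. For $c\in[c_0,c_1]$ and $\ell\in[\Lambda,2\Lambda]$, define
\begin{align*}
\Omega(c,\ell)&=\{(t,x):t\leq\Lambda,\ x\cdot\omega<2c(t-\Lambda)-\ell\},\\
a(c,\ell)&=\sup_{t\leq\Lambda}\|\one_{\Omega(c,\ell)}u(t)\|_{L^4}.
\end{align*}
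These sets shrink as $c$ and $\ell$ increase, and they lie in $\{x\cdot\omega<-\Lambda\}$. We use \eqref{contra} for very negative times, \eqref{out} and $\omega\cdot\xi>0$ for large positive times, and compactness in between. This shows that $a(c_0,\Lambda)\leq2\eps_0$ for large $\Lambda$.

\emph{Step 1. A recursive inequality.} Suppose that $0<\kappa\leq1$, that $\kappa^2\Lambda$ is sufficiently large, and that the parameters stay in the above ranges. We claim that
\begin{equation}\label{rec}
a(c+3\kappa,\ell+\kappa\Lambda)\leq C_K\,a(c,\ell)^{\frac53}+C\Lambda e^{-\delta_1\kappa^2\Lambda}.
\end{equation}
Here $C_K$ depends only on $K$, and $C,\delta_1>0$ are independent of $c,\ell,\kappa,\Lambda$.

For each $n\geq2$ there is a smooth nondecreasing function $\chi$ such that
\[
\chi=0\text{ on }(-\infty,c+\kappa],\qquad\chi=1\text{ on }[c+2\kappa,\infty),\qquad\|\chi^{(n)}\|_{L^\infty}\leq(4n/\kappa)^n.
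\]
To construct it, convolve a step function with $n$ normalized indicator functions of intervals of length $\kappa/(2n)$, and then mollify. We take $n=\lfloor\kappa^2\Lambda/12\rfloor$.

Let $F=Vu-|u|^2u$. Since $\chi(D_\omega)u_-=0$, for $t\leq\Lambda$ we have
\begin{equation}\label{twosided}
\begin{aligned}
u(t)={}&-i\int_{-\infty}^t\chi(D_\omega)e^{i(t-s)\Delta}F(s)\,ds\\
&+(1-\chi(D_\omega))\Bigl[e^{i(t-\Lambda)\Delta}u(\Lambda)+i\int_t^\Lambda e^{i(t-s)\Delta}F(s)\,ds\Bigr],
\end{aligned}
\end{equation}
where the first integral converges weakly. We split $F$ and $u(\Lambda)$ into their parts inside and outside $\Omega=\Omega(c,\ell)$. We then estimate \eqref{twosided} on the time-$t$ slice of $\Omega'=\Omega(c+3\kappa,\ell+\kappa\Lambda)$.

At time $s$, the outside parts are supported in $x\cdot\omega\geq2c(s-\Lambda)-\ell$. We apply Lemma~\ref{L:mult}(ii) to $\chi$ with speed $c+\kappa$ when $s<t$, and to $1-\chi$ with speed $c+2\kappa$ when $t\leq s\leq\Lambda$. The corresponding gaps $d$ are
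\[
2\kappa(t-s)+6\kappa(\Lambda-t)+\kappa\Lambda\qtq{and}4\kappa(t-s)+6\kappa(\Lambda-t)+\kappa\Lambda.
\]
Both are at least $\kappa(\Lambda+|t-s|)$. The operator norms are therefore at most
\[
\Bigl(\frac{4n}{\kappa^2(\Lambda+|t-s|)}\Bigr)^n\leq e^{-n}\Bigl(\frac\Lambda{\Lambda+|t-s|}\Bigr)^2.
\]
As $F$ is bounded in $L^2$, the outside parts contribute $\cO(\Lambda e^{-n})$ in $L^2$.

The inside part of $u(\Lambda)$ is $\cO(e^{-\delta\Lambda})$ in $L^2$, by Proposition~\ref{P:rate} and $\omega\cdot\xi>0$. For the inside part of $F$, H\"older's inequality and \eqref{V} give
\[
\|\one_\Omega F(s)\|_{L^{4/3}\cap L^{8/7}}\leq\beta:=C_K\,a(c,\ell)^{\frac52}+Ce^{-\Lambda}.
\]
We apply Lemma~\ref{L:mult}(i) with $r=4$ when $|t-s|\leq1$, and with $r=8$ when $|t-s|>1$. The kernels $|t-s|^{-3/4}$ and $|t-s|^{-9/8}$ are integrable on these ranges. The constants are absolute, because $\chi$ is monotone.

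Altogether, on the slice of $\Omega'$ we have $u(t)=u_1+u_2+u_3$, with
\[
\|u_1\|_{L^2}\lesssim\Lambda e^{-n}+e^{-\delta\Lambda}
\]
and with $\|u_2\|_{L^4}+\|u_3\|_{L^8}$ bounded by an absolute multiple of $\beta$. Partition the slice according to which $|u_j|$ is largest, so that $|u|\leq3|u_j|$ on the $j$-th piece. On the first piece we use $\|f\|_{L^4}\leq\|f\|_{L^2}^{1/4}\|f\|_{L^6}^{3/4}$. On the third we use $\|f\|_{L^4}\leq\|f\|_{L^2}^{1/3}\|f\|_{L^8}^{2/3}$. Since $\|u(t)\|_{H^1}\leq K$, this proves \eqref{rec}.

\emph{Step 2. Iteration.} Choose $L_0\geq1$ with $C_Ke^{-L_0/6}\leq\frac12$, and set $\eps_0=\frac12e^{-L_0}$. Define
\[
L_j=(\tfrac32)^jL_0,\qquad\kappa_j^2=\frac{2(L_j+\log\Lambda)}{\delta_1\Lambda}.
\]
For large $\Lambda$, inequality \eqref{rec} with $\kappa=\kappa_j$ improves the bound $a\leq e^{-L_j}$ to $a\leq e^{-L_{j+1}}$. Starting from $a(c_0,\Lambda)\leq e^{-L_0}$, we apply it for all $j$ with $L_j\leq\delta_2\Lambda$. For these $j$,
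\[
\sum_j\kappa_j\lesssim\delta_2^{\frac12}+\Lambda^{-\frac12}(\log\Lambda)^{\frac32}.
\]
If $\delta_2>0$ is small and $\Lambda$ is large, then $3\sum_j\kappa_j\leq\min\{c_1-c_0,1\}$, so all steps are admissible. We conclude that $a(c_1,2\Lambda)\leq e^{-\delta_2\Lambda}$.

On each slice of $\Omega(c_1,2\Lambda)$, the function $\theta U$ is $\cO(e^{-\Lambda})$ in $L^4$. For $t\geq\Lambda$ we can use \eqref{h}. It follows that
\[
\sup_{t\in\R}\|h(t)\|_{L^4(2c_1t-x\cdot\omega>2(c_1+1)\Lambda)}\lesssim e^{-\delta\Lambda}\qtq{for all large}\Lambda.
\]
Hence $\|\rho_{q,c_1}h(t)\|_{L^4}$ is bounded for all small $q$. Now let $c\in(c_1,v)$. For $t\leq0$ we have $\rho_{q,c}\leq\rho_{q,c_1}$. For $t\geq0$,
\[
\|\rho_{q,c}h\|_{L^4}\leq e^{2qvt}\|\rho_{2q,c_1}h\|_{L^4}^{\frac12}\|h\|_{L^4}^{\frac12},
\]
which is bounded for small $q$ by \eqref{h}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:local}]
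Suppose that \eqref{Pq} holds for all $q\in(0,q_0)$, where $q_0\leq1$. Let $q_1=\min\{2q_0,1\}$. We prove \eqref{Pq} and \eqref{vanish} for all $q\in(0,q_1)$. In view of Lemma~\ref{L:initial}, this suffices.

Let $0<q<q_1$ and $c_1<c<v$. We claim that $\|\rho_{q,c}G(t)\|_{L^1\cap L^{4/3}}$ is bounded. For the cubic term,
\begin{equation}\label{cubic}
\|\rho_{q,c}|h|^3\|_{L^1\cap L^{4/3}}\lesssim\|\rho_{q/2,c}h\|_{L^4}^2\|h\|_{L^2\cap L^4}.
\end{equation}
The terms $Vh$ and $\theta VW$, and the last term in \eqref{S1}, are controlled by \eqref{V}, \eqref{h}, and $0<qc<v$. The remaining terms are controlled by \eqref{rho} and \eqref{h}, since $q<1$ and $q(c-\omega\cdot\xi)<v$. This proves the claim.

Since $c$ ranges over an open interval, these norms of $G$ in fact decay exponentially as $t\to\pm\infty$. The same is true of the norms in \eqref{Pq} when $q<q_0$.

Fix $t$. For $k$ as in \eqref{k} with $0<q<q_1$, define
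\begin{align*}
\Phi^+(\zeta,\eta)&=i\int_t^\infty e^{i(s-t)k^2}\hat G(s,k)\,ds&&(p<v),\\
\Phi^-(\zeta,\eta)&=-i\int_{-\infty}^te^{i(s-t)k^2}\hat G(s,k)\,ds&&(p>c_1).
\end{align*}
The integrand is bounded by $e^{-2qct}e^{2q(p-c)(s-t)}\|\rho_{q,c}G(s)\|_{L^1}$. So $\Phi^\pm$ are continuous, and holomorphic in $\zeta$. Furthermore, $\Phi^+$ is bounded on $\{p\leq c\}$ and $\Phi^-$ is bounded on $\{p\geq c\}$, locally uniformly in $q$.

First suppose that $q<q_0$. The Fourier transform $g(s)$ of $e^{-qx\cdot\omega}h(s)\in L^4$ is a tempered distribution in $(p,\eta)$, and it solves $i\partial_sg=k^2g+\hat G(s,k)$. Pair this equation with $e^{i(s-t)k^2}\phi(p,\eta)$, where $\phi\in C_c^\infty(\{p<c\})$, and integrate over $s\in[t,s_1]$. The boundary term at $s_1$ is bounded by $\|\rho_{q,c}h(s_1)\|_{L^4}$ times a power of $s_1$, so it vanishes as $s_1\to\infty$. Thus $g(t)=\Phi^+$ on $\{p<v\}$. In the same way, $g(t)=\Phi^-$ on $\{p>c_1\}$.

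It follows that $\Phi^+=\Phi^-$ for $c_1<p<v$ and $q<q_0$. By analytic continuation in $\zeta$, this holds for all $q<q_1$, which is \eqref{vanish}.

The two functions therefore combine into one function $\Phi$, which is holomorphic in $\zeta$ for $0<q<q_1$ and bounded on closed substrips. For $\phi\in C_c^\infty(\R^3)$, Cauchy's theorem shows that
\[
(2\pi)^{-3}\iint\Phi(p-iq,\eta)\hat\phi(-k)\,dp\,d\eta
\]
is independent of $q\in(0,q_1)$. For $q<q_0$ it equals $\int h(t)\phi\,dx$. Hence, for every $q<q_1$, the function $e^{-qx\cdot\omega}h(t)$ is the inverse Fourier transform of $\Phi(\cdot-iq,\cdot)$. Using $\Phi^+$ for $p<c$ and $\Phi^-$ for $p>c$, we can write this as
\[
[\rho_{q,c}h](t)=-i\int_\R\operatorname{sgn}(\tau)\,e^{i\tau q^2}\chi_\tau(D_\omega)e^{i\tau\Delta}[\rho_{q,c}G](t-\tau)\,d\tau,
\]
where $\chi_\tau(p)=\one_{\{\tau(p-c)>0\}}e^{-2q\tau(p-c)}$. These multipliers are bounded by $1$ and have variation $2$. By Lemma~\ref{L:mult}(i),
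\[
\|\rho_{q,c}h(t)\|_{L^4}\lesssim\int_\R|t-s|^{-\frac34}\|\rho_{q,c}G(s)\|_{L^{4/3}}\,ds\lesssim1.\qedhere
\]
\end{proof}

\section{Proof of the main result}\label{S:proof}

We keep the assumptions and notation of Section~\ref{S:local}, and show that \eqref{vanish} forces $V\equiv0$.

\begin{proof}[Proof of Theorem~\ref{T2}]
\emph{Step 1. Elimination of $Vh$.} For $-2v<\Im E<0$, write $\tilde g(E)=\int_\R e^{iEt}g(t)\,dt$. By \eqref{h}--\eqref{S1}, this integral converges in $L^2$ for $h$ and for each of the three terms of $S$. Equation \eqref{heq} gives $\tilde h(E)=-(H-E)^{-1}\tilde S(E)$. Thus \eqref{vanish} becomes
\begin{equation}\label{Aid}
\cA[\theta VW](k)=\cA[i\theta'W](k)-\cA[S_1](k)\qquad(c_1<p<v,\ 0<q<1),
\end{equation}
where
\[
\cA[g](k):=\iint e^{ik^2t-ik\cdot x}g\,dx\,dt-\int e^{-ik\cdot x}\,V(H-k^2)^{-1}\tilde g(k^2)\,dx.
\]
The point $\zeta_*:=v-i$ is a corner of the rectangle in \eqref{Aid}. We set $E_*=\zeta_*^2$, so that $\Im E_*=-2v$.

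\emph{Step 2. The right side is meromorphic.} We claim that there is a disc $\mathbb D$ centered at $\zeta_*$ such that, for every small $\eta$, the right side of \eqref{Aid} extends meromorphically to $\zeta\in\mathbb D$.

For the first integral in $\cA[S_1]$, it suffices to check that $\|\rho_{q,p}S_1(t)\|_{L^1}\lesssim e^{-\delta|t|}$, uniformly for $(q,p)$ near $(1,v)$. By \eqref{rho}, the bracket in \eqref{S1} contributes, for $t\geq0$, at most a constant times
\[
e^{[2q(p-\omega\cdot\xi)-b]t}+e^{[2qp-2(1+\sigma)v]t}.
\]
Since $\omega\cdot\xi>0$, both exponents are negative if $b$ is close to $2v$. For the cubic term, fix $c\in(c_1,v)$. By \eqref{cubic} and Proposition~\ref{P:local},
\[
\|\rho_{q,p}|h|^3\|_{L^1}\lesssim e^{2q(p-c)t}\|h(t)\|_{H^1}.
\]
As $0<q(p-c)<v$, this decays exponentially in both time directions.

The first integral in $\cA[i\theta'W]$ is an entire function of $k$ multiplied by
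\[
\hat Q(k-\xi)=\frac{\widehat{Q^3}(k-\xi)}{1+(k-\xi)^2}.
\]
The numerator is holomorphic for $|\Im k|<3$, and the denominator is a nonzero polynomial in $\zeta$. So this term is meromorphic.

We turn to the second integral in $\cA$. Since $E_*\notin\R$, there is a small $\eps>0$ such that $e^{-\eps\langle x\rangle}(H-E)^{-1}e^{\eps\langle x\rangle}$ is bounded on $L^2$ and holomorphic for $E$ near $E_*$. Indeed, conjugation by the weight changes $H$ by a first-order operator of size $\cO(\eps)$, as in \cite{CT}. By \eqref{h} and \eqref{S1},
\[
\|e^{-\eps\langle x\rangle}(i\theta'W-S_1)(t)\|_{L^2}\lesssim\min\{1,e^{-(2v+\delta)t}\}.
\]
The time transform of this weighted function is therefore holomorphic near $E_*$. Finally, $e^{-ik\cdot x}e^{\eps\langle x\rangle}V$ is an entire $L^2$-valued function of $k$. This proves the claim.

\emph{Step 3. The left side contains a logarithm.} Let $\mu=\mu(E)$ be as in \eqref{phiE}, so that $\mu(E_*)=-i$. For $-2v<\Im E<0$ we have $-1<\Im\mu<0$. The substitution $s=2vt-x_1$ gives
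\[
\int_\R e^{iEt}W(t,x)\,dt=\frac{e^{i(v+\mu)x_1}}{2v}\,g_\mu(x'),\qquad g_\mu(x'):=\int_\R e^{i\mu s}Q(s,x')\,ds.
\]
Let $\nu=\sqrt{1+\mu^2}$ with $\Re\nu>0$. The equation for $Q$ implies
\[
(\nu^2-\Delta_{x'})g_\mu=\Gamma_\mu,\qquad \Gamma_\mu(x'):=\int_\R e^{i\mu s}Q^3(s,x')\,ds.
\]
Hence $g_\mu=\frac1{2\pi}K_0(\nu|\cdot|)*\Gamma_\mu$, where the convolution is taken on $\R^2$ and $K_0$ is the modified Bessel function of the second kind. Near $\mu=-i$, the function $\Gamma_\mu$ is holomorphic in $\mu$ and is $\cO(e^{-|x'|})$.

The series expansion of $K_0$ has the form
\[
K_0(\nu r)=-\bigl(\tfrac12\log\nu^2+\log r\bigr)I_0(\nu r)+\Psi(\nu^2r^2),
\]
where $\Psi$ is entire and $|\Psi(w^2)|\lesssim e^{2|w|}$. For small $|\nu|$, the convolution $I_0(\nu|\cdot|)*\Gamma_\mu$ is a smooth radial solution of $\Delta_{x'}g=\nu^2g$. It therefore equals $\beta(\mu)I_0(\nu|x'|)$, where
\[
\beta(\mu)=\int_{\R^2}I_0(\nu|x'|)\Gamma_\mu(x')\,dx',\qquad\beta(-i)=\int_{\R^3}e^{x_1}Q^3\,dx>0.
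\]
The time transform of $(1-\theta)W$ is holomorphic for $\Im E<0$ and bounded in $x$. We conclude that
\[
\widetilde{\theta W}(E,x)=-\frac{\beta(\mu)}{8\pi v}\log(1+\mu^2)\,\varphi_E(x)+b_E(x),
\]
where $b_E$ is holomorphic in a full neighborhood of $E_*$ and satisfies $|b_E(x)|\lesssim e^{C|x|}$ there.

On the set $\mathcal D=\{k\in\C^3:k^2\notin[0,\infty)\}$, define
\[
\mathfrak a(k)=\int e^{-ik\cdot x}\,V(\varphi_{k^2}+w_{k^2})\,dx,\qquad w_E:=-(H-E)^{-1}[V\varphi_E]\in H^2.
\]
By \eqref{V}, $\mathfrak a$ is holomorphic on $\mathcal D$. After shrinking $\mathbb D$, we have shown that for small $\eta$,
\begin{equation}\label{log}
\cA[\theta VW](k)=-\frac{\beta(\mu)}{8\pi v}\log(1+\mu^2)\,\mathfrak a(k)+(\text{a function holomorphic in }\zeta\in\mathbb D).
\end{equation}
Here $\mu=\mu(k^2)$, and $\beta(\mu)$ does not vanish for $\zeta\in\mathbb D$.

\emph{Step 4. The coefficient vanishes.} Fix a small $\eta$. Then $1+\mu(k^2)^2$, as a function of $\zeta$, has a simple zero in $\mathbb D$. Suppose that $\zeta\mapsto\mathfrak a(\zeta\omega+\eta)$ is not identically zero on $\mathbb D$. By \eqref{Aid}, Step~2, and \eqref{log}, the function $\log(1+\mu^2)$ then agrees on an open subset of $\mathbb D$ with a meromorphic function on $\mathbb D$. The derivative of that function equals $\partial_\zeta(1+\mu^2)/(1+\mu^2)$ throughout $\mathbb D$, and so has a nonzero residue. This is impossible for the derivative of a meromorphic function.

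Therefore $\mathfrak a(\zeta\omega+\eta)=0$ for all $\zeta\in\mathbb D$ and all small real $\eta\perp\omega$. It follows that every Taylor coefficient of $\mathfrak a$ at $\zeta_*\omega$ is zero. The set $\mathcal D$ is connected, because it is the image of the connected set $\{\Im s>0\}\times\{n\in\C^3:n^2=1\}$ under $(s,n)\mapsto sn$. Hence $\mathfrak a\equiv0$ on $\mathcal D$.

\emph{Step 5. Positivity.} Take $E=-1$. Then $\mu$ and $\nu=\sqrt{1+\mu^2}$ are real. Write $\varphi=\varphi_{-1}$ and $w=w_{-1}$. For $n\in\mathbb S^1$, the vector $k_n=(v+\mu,i\nu n)$ satisfies $k_n^2=(v+\mu)^2-1-\mu^2=-1$. Moreover,
\[
\frac1{2\pi}\int_{\mathbb S^1}e^{-ik_n\cdot x}\,dn=e^{-i(v+\mu)x_1}I_0(\nu|x'|)=\overline{\varphi(x)}.
\]
We average the identity $\mathfrak a(k_n)=0$ over $n$, and use $(1-\Delta)w=-V(\varphi+w)$. This gives
\[
0=\int V(\varphi+w)\bar\varphi\,dx=\int V|\varphi+w|^2+|\nabla w|^2+|w|^2\,dx.
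\]
Since $V\geq0$, we obtain $w=0$ and $V|\varphi|^2=0$. But $|\varphi|=I_0(\nu|x'|)\geq1$, so $V\equiv0$. This contradicts \eqref{V} and proves Theorem~\ref{T2}, and with it Corollary~\ref{C} and Theorem~\ref{T1}(i).
\end{proof}

\end{document}
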